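# Sharp volume bounds for quantum invariants of fibered 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential growth rate of the norm of a product of cyclic quantum dilogarithms along any sequence of cluster mutations. It is the maximum of the corresponding sum of Bloch–Wigner dilogarithms. We deduce the upper bound, with the conjectured constant, in three volume conjectures: Chen–Yang's for all fibered 3-manifolds with boundary, Kashaev's for all fibered knots at odd levels, and Bonahon–Wong–Yang's for all pseudo-Anosov maps of punctured surfaces, at characters carried by periodic edge weights.

## 1. Introduction

### 1.1. Background

Kashaev and Reshetikhin [KR] expressed the braiding of cyclic modules over quantum $gl_2$ through the cyclic quantum dilogarithm. This braiding gives invariants of links with flat connections [BGPR], and for $sl_2$ it factors into four cyclic dilogarithms [MR]. The central question about such operators is whether their size measures hyperbolic volume.

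Write $\operatorname{Vol}(M)=v_3\|M,\partial M\|$, where $v_3$ is the volume of the regular ideal tetrahedron. This is the total volume of the hyperbolic pieces of $M$. The conjectures of Kashaev–Murakami–Murakami [Ka, MM], Chen–Yang [CY, DK1] and Bonahon–Wong–Yang [BWY1] predict, respectively, that
$$\tfrac{2\pi}N\log|J_N(K;e^{2\pi i/N})|,\qquad \tfrac{2\pi}N\log TV_N(M;e^{2\pi i/N}),\qquad \tfrac{4\pi}N\log|\operatorname{Tr}\Lambda_{\varphi,N}|$$
tend to $\operatorname{Vol}(S^3\setminus K)$, $\operatorname{Vol}(M)$ and $\operatorname{Vol}(M_\varphi)$. Here $J_n$ is the colored Jones polynomial, equal to $1$ on the unknot, and $TV_N$ is the Turaev–Viro invariant. The manifold $M_\varphi$ is the mapping torus of $\varphi$. The operator $\Lambda_{\varphi,N}$ is the intertwiner, normalized by $|\det|=1$, attached to $\varphi$, a $\varphi$-invariant character and invariant puncture weights. In the last two conjectures $N$ is odd.

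These conjectures are known for particular manifolds and families:

- The first holds for various knots with few crossings; see for instance [Oh].
- The second holds for fundamental shadow links [BDKY], some of their fillings [Sh, MWYY], and other families surveyed in [KMW].
- The third holds for the figure-eight monodromy [BWY2], and [BWY1] announces a family of once-punctured torus maps. See also [BB].

Even the predicted upper bounds have been open in general. The best general estimates I know are $v_8(c(K)-2)$ for the first limit [GL], where $c(K)$ is the crossing number and $v_8$ the volume of the regular ideal octahedron, and $C\operatorname{Vol}(M)$ for the second, with a very large universal constant $C$ [DK1].

### 1.2. Results

Fix an integer $a\ge1$. Throughout, $N\to\infty$ through odd integers prime to $a$, and
$$\nu=N/a,\qquad \zeta=e^{2\pi i/\nu},\qquad q=(-1)^ae^{\pi i/\nu}.$$
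Thus $q^2=\zeta$ and $q^N=1$.

**Theorem A.**

1. If a compact oriented 3-manifold $M$ with nonempty boundary fibers over the circle, then
$$\limsup \tfrac{2\pi}N\log TV_N(M;e^{2\pi i/N})\le \operatorname{Vol}(M).$$
2. If $K\subset S^3$ is a fibered knot, then
$$\limsup \tfrac{2\pi a}N\log\max_{1\le n\le N}|J_n(K;e^{2\pi ia/N})|\le \operatorname{Vol}(S^3\setminus K).$$
The Kashaev invariant is the case $a=1$, $n=N$.
3. Let $\varphi$ be a pseudo-Anosov map of a punctured surface. Fix an irreducible invariant character carried by a periodic edge weight system in the sense of [BWY1], for example a hyperbolic character. For any invariant puncture weights,
$$\limsup\tfrac{4\pi}N\log|\operatorname{Tr}\Lambda_{\varphi,N}|\le\operatorname{Vol}(M_\varphi).$$

I do not prove the matching lower bounds for these three invariants. Theorem A follows from a result on operator norms, for which I prove both bounds.

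Let $\Gamma=\mathbb Z^d$ have basis $e_1,\dots,e_d$ and an integral skew form $\langle\,,\rangle$. Mutation at $k$ replaces $e_k$ by $-e_k$ and each other $e_l$ by $e_l+[\langle e_l,e_k\rangle]_+e_k$. Fix a sequence of $n$ mutations, and let $\gamma_j$ be the vector that is negated at step $j$. For $x\in\operatorname{Hom}(\Gamma,\mathbb C^*)$ put
$$Y_j=x(\gamma_j)\prod_{l<j}(1+Y_l)^{\langle\gamma_l,\gamma_j\rangle}.\tag{1.1}$$
Let $\mathcal X$ be the set of $x$ for which no $Y_j$ equals $-1$. With $D$ the Bloch–Wigner dilogarithm, put
$$V=\sup_{x\in\mathcal X}\Big|\sum_jD(-Y_j)\Big|.$$

Let $\mathcal A$ be the $C^*$-algebra with a basis of unitaries $U^\lambda$, $\lambda\in\Gamma/N\Gamma$, satisfying $U^\lambda U^{\lambda'}=q^{\langle\lambda,\lambda'\rangle}U^{\lambda+\lambda'}$. Choose a character $\chi$ with $\chi^N=x$ and numbers $y_j$ with $y_j^N=1+Y_j$. Put $\xi_j=\chi(\gamma_j)\prod_{l<j}y_l^{\langle\gamma_l,\gamma_j\rangle}$. The cyclic dilogarithm $\psi_j$ is the function on $N$-th roots of unity determined, up to a phase, by
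$$y_j\psi_j(\zeta w)=(1+q\xi_jw)\psi_j(w),\qquad\prod_w|\psi_j(w)|=1.\tag{1.2}$$
Set
$$\Pi_N(x)=\psi_1(U^{\gamma_1})\cdots\psi_n(U^{\gamma_n})\in\mathcal A.$$
Changing $\chi$ changes $\Pi_N$ by a $*$-automorphism, and changing $y_j$ multiplies it by a unitary. So its norm depends only on $x$.

**Theorem B.**

1. For every $x\in\mathcal X$, $\ \limsup\frac{2\pi}\nu\log\|\Pi_N(x)\|\le V$.
2. The functions $\frac{2\pi}\nu\log\|\Pi_N\|$ converge to the constant $V$ in $L^1_{\rm loc}(\mathcal X)$.

For a flip sequence representing $\varphi^k$, with $\varphi$ pseudo-Anosov, Lemma 5.1 gives $V=k\operatorname{Vol}(M_\varphi)+o(k)$. So the growth of these norms determines the volume of every cusped fibered hyperbolic 3-manifold.

### 1.3. Method

Fourier coefficients of $\Pi_N$ are $n$-fold exponential sums. Section 2 shows that, after a generic perturbation of the cone angles, their growth rate is the volume of a solution of the gluing equations. As the perturbation tends to zero, such solutions may escape to infinity. Sections 3 and 4 use the quantum Laurent phenomenon to show that escaping solutions never govern the growth. Sections 5 and 6 apply the result to high powers of the monodromy.

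The use of Poisson summation follows [Oh], and the link between finite sums and Faddeev's function is related to [GK]. Step 3 of Section 2 is modeled on the non-characteristic deformation lemma of [KS]. Lemma 3.2 is a Cauchy–Kovalevskaya type estimate, and Lemma 5.1 adapts an idea of [BF].

The letter $C$ denotes constants independent of $N$.

## 2. Exponential sums with generic parameters

### 2.1. Statement

Let $\Phi_{\mathsf b}$ be Faddeev's quantum dilogarithm with $\mathsf b=\nu^{-1/2}$, and put $\Phi(t)=\Phi_{\mathsf b}\big(i(t-\frac12)/\mathsf b+i\mathsf b/2\big)^{-1}$. We use its standard properties [AK]. It is holomorphic for $\operatorname{Re}t>-1/\nu$, and
$$\Phi(t)=(1-e^{2\pi it})\,\Phi(t-1/\nu),\qquad\Phi(t+1)=(1-e^{2\pi i\nu t})\,\Phi(t).\tag{2.1}$$
Locally uniformly in $0<\operatorname{Re}t<1$,
$$\Phi(t)=e^{\nu g(t)}\big((1-e^{2\pi it})^{1/2}+o(1)\big),\qquad g(t)=-\frac{\operatorname{Li}_2(e^{2\pi it})}{2\pi i}.\tag{2.2}$$
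Extend $g$ continuously to the closed strip. Iterating the first equation of (2.1) about $\delta\nu$ times and letting $\delta\to0$ gives
$$|\Phi(t)|\le e^{\nu\operatorname{Re}g(t)+o(\nu)},\qquad|\Phi(\kappa/\nu)|=e^{o(\nu)}.\tag{2.3}$$
The first estimate is uniform on compact subsets of the closed strip. The second holds for fixed $\kappa$ with $\operatorname{Re}\kappa\ge1$.

In Sections 2–4 we restrict $N$ to one residue class modulo $2a$. Fix a symmetric integer $n\times n$ matrix $Q$ and $c\in\mathbb C^n$. For $m\in c+\mathbb Z^n$ put
$$E_m(t)=e^{\pi i\nu\,t\cdot Qt+2\pi i\,m\cdot t}\prod_j\Phi(t_j),\qquad S^\kappa(m)=\sum_{0\le k_j<N}E_m\Big(\frac{\kappa+k}\nu\Big).$$
We allow only fixed $\kappa\in\mathbb C^n$ with $\operatorname{Re}\kappa_j\ge1$ for which the summand is $N$-periodic in each $k_j$. Let $S$ be a finite linear combination of such sums, with coefficients independent of $N$.

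For $\vartheta\in\mathbb R^n$, the *gluing equations* for $z\in(\mathbb C\setminus\{0,1\})^n$ are
$$G_j(z):=(1-z_j)\prod_lz_l^{Q_{jl}}=e^{-2\pi i\vartheta_j}.\tag{2.4}$$
The *height* of $z$ is $h(z)=-\frac1{2\pi}\sum_jD(z_j)$. Note that $|h|<n$. Call $\vartheta$ *generic* if:

- $G$ is a finite unramified covering over a neighborhood of $e^{-2\pi i\vartheta}$;
- no solution has a real coordinate;
- any two local branches of solutions with equal heights at $\vartheta$ have equal heights at all nearby real points.

Generic points form an open dense set. Indeed, the logarithmic Jacobian $\mathsf J=Q-\operatorname{diag}(z_j/(1-z_j))$ is generically invertible, so $G$ is dominant. Suppose $z_j$ were real on an open set of real $\vartheta$. Then the $j$-th row $v$ of $\mathsf J^{-1}$ would be purely imaginary. This contradicts $(\mathsf Jv)_j=1$, since the $j$-th row of $\mathsf J$ is real. The third condition holds generically by analyticity.

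Write $t=s+ir$ and $z_j=e^{2\pi it_j}$. For $l\in\mathbb Z^n$ put
$$f_l(t)=\pi i\,t\cdot Qt+2\pi i(\vartheta+l)\cdot t+\sum_jg(t_j),\qquad h_l=\operatorname{Re}f_l.$$
Since $g'=\log(1-z)$, for generic $\vartheta$ the solutions of (2.4) correspond bijectively to pairs $(l,t)$ with $s\in(0,1)^n$ and $df_l(t)=0$. The definition of $D$ gives
$$h_l-r\cdot\partial_rh_l=h(z).\tag{2.5}$$
Along a branch $\sigma$ of solutions, the critical value $f_\sigma(\vartheta)$ is holomorphic in $\vartheta$. For real $\vartheta$ its real part is the height, and
$$\partial h/\partial\vartheta_j=\log|z_j|.\tag{2.6}$$

**Proposition 2.1.** Let $\vartheta$ be generic and $B>n$. One of the following holds as $N\to\infty$, uniformly for $m/\nu$ in a neighborhood of $\vartheta$.

(a) $|S(m)|\le e^{-B\nu}$.

(b) There is a nonempty set $\Sigma$ of branches of equal height such that
$$S(m)=\nu^{n/2}\sum_{\sigma\in\Sigma}\big(a_\sigma(m/\nu)+o(1)\big)e^{\nu f_\sigma(m/\nu)},$$
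where the $a_\sigma$ are holomorphic, nowhere zero and independent of $N$.

Call the branches in $\Sigma$ *active*. Replacing $m$ by $m+v$ multiplies the term of $\sigma$ by $z_\sigma^v+o(1)$, and the characters $v\mapsto z_\sigma^v$ are distinct. This has three consequences:

- In case (b), the maximum of $|S(m+v)|$ over a fixed finite box of $v$ has growth rate exactly the active height.
- The $a_\sigma$ are determined by $S$.
- The alternative (a) or (b), and the set $\Sigma$, are locally constant on the generic set.

### 2.2. Proof of Proposition 2.1

**Step 1. A filtered complex.** Let $\mathbf 1_j$ be the $j$-th unit vector and put $\omega_l=E_m(t)e^{2\pi i\nu\,l\cdot t}\,dt$. By (2.1),
$$\omega_l(t+\mathbf 1_j)=\alpha_{j,l}\big(\omega_{l+Q\mathbf 1_j}(t)-\omega_{l+Q\mathbf 1_j+\mathbf 1_j}(t)\big),\qquad\alpha_{j,l}=e^{\pi i\nu(Q_{jj}+2l_j)+2\pi ic_j}.$$
The constants $\alpha_{j,l}$ are independent of $N$ and $m$, and their moduli are independent of $l$.

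Fix $R\ge1$, to be chosen in Step 3. Let $\mathcal C$ be the complex spanned over $\mathbb C$ by symbols $\Delta[l]$, where $l\in\mathbb Z^n$ and $\Delta$ is a smooth singular simplex in $\{s\in[0,1]^n,\ |r|\le R\}$. We impose the relations
$$(\Delta+\mathbf 1_j)[l]=\alpha_{j,l}\big(\Delta[l+Q\mathbf 1_j]-\Delta[l+Q\mathbf 1_j+\mathbf 1_j]\big)\quad\text{for }\Delta\subset\{s_j=0\}.\tag{2.7}$$
These rules commute, because translations do. So the simplices not contained in any face $s_j=1$ give a basis. Chains have supports in the compact space $X=(\mathbb R/\mathbb Z)^n\times\{|r|\le R\}$.

The functional $I(\Delta[l])=\int_\Delta\omega_l$ is well defined on $\mathcal C_n$ and vanishes on boundaries. On the face $s_j=0$ we have
$$h_l(t+\mathbf 1_j)=\max\big(h_{l+Q\mathbf 1_j}(t),\,h_{l+Q\mathbf 1_j+\mathbf 1_j}(t)\big),\tag{2.8}$$
and the two arguments of the maximum differ by $2\pi r_j$.

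Let $\mathcal C^\lambda$ be spanned by the $\Delta[l]$ with $h_l<\lambda$ on $\Delta$. By (2.8) it is spanned by basis elements. By (2.3), any fixed chain in $\mathcal C^\lambda$ has $I=O(e^{(\lambda-\epsilon)\nu})$ for some $\epsilon>0$, provided $m/\nu$ is near $\vartheta$.

**Step 2. The sum as an integral.** We construct a finite chain $\gamma'$, independent of $N$ and $m$, with
$$\partial\gamma'\in\mathcal C^{-B-2},\qquad S(m)=\nu^nI(\gamma')+O(e^{-(B+1)\nu}).\tag{2.9}$$
By linearity we may take $S=S^\kappa$. Use the translation rules to move unit cubes to $[0,1]^n$, and consider the formal sum
$$\gamma=\sum_le^{-2\pi i\,l\cdot\kappa}\,[0,a]^n[l]=\sum_lb_l\,[0,1]^n[l].$$
The $b_l$ are independent of $N$, and $|b_l|\le C|e^{-2\pi il\cdot\kappa}|$.

This is a cycle. The ratio $E_m(t+a\mathbf 1_j)/E_m(t)$ is a Laurent polynomial in the variables $e^{2\pi i\nu t}$, and by periodicity it equals $1$ at $e^{2\pi i\kappa}$. Multiplication by it therefore fixes the formal series $\sum_le^{-2\pi il\cdot\kappa}e^{2\pi i\nu l\cdot t}$, so opposite faces cancel.

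Let $\beta$ be a smooth probability density supported in $(-1,0)^n$. Let $I^\beta$ be the $\beta(u)$-average of $I$ over the translates of a chain by $(\kappa+u)/\nu$. Poisson summation for the smooth compactly supported function $E_m((\kappa+u)/\nu)\,(1_{[0,N]^n}*\beta)(u)$ gives
$$S^\kappa(m)=\nu^nI^\beta(\gamma).$$

We now push sheet $l$ to $r=v(l):=l/|l|$, with $v(0)=0$. Let $\mathcal K\subset\mathcal C$ be spanned by the faces of the cubes $[0,1]^n[l]$ at $r=0$. Let $\mathcal B$ be the complex of affine simplices in the unit $r$-ball. The cross product maps $\mathcal K\otimes\mathcal B$ to $\mathcal C$.

Send the vertex on sheet $l$ to the point $r=v(l)$ on that sheet, and extend by coning in the $\mathcal B$ factor, by induction on dimension. This gives a chain map $\Theta:\mathcal K\to\mathcal K\otimes\mathcal B$ and a homotopy $\mathsf H$ from the inclusion to $\Theta$. The boundary operator changes $l$ by a bounded amount. Hence the images of a cell on sheet $l$ have boundedly many terms, with bounded coefficients, on sheets $l'$ with $|l'-l|\le C$. For $\Theta$, their $r$-vertices are points $v(l'')$ with $|l''-l|\le C$. For $\mathsf H$, the vertex $0$ also occurs. Therefore
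$$l'\cdot r\ge|l|-C\ \text{ on the image under }\Theta,\qquad l'\cdot r\ge-C\ \text{ on the image under }\mathsf H.$$

For fixed $N$, the second inequality and integration by parts in $u$ show that all terms arising from $\Theta\gamma-\gamma=\partial\mathsf H\gamma+\mathsf H\partial\gamma$ contribute $O(|l|^{-\infty})$ to $I^\beta$. So we may rearrange the sums, and $I^\beta(\gamma)=I^\beta(\Theta\gamma)$.

By the first inequality, for large $N$ the series $I(\Theta\gamma+v)$ converges geometrically, uniformly for $v$ on the segment from $0$ to $(\kappa+u)/\nu$. It is independent of $v$ by Stokes' theorem, since $\Theta\gamma$ is a cycle. Thus $S^\kappa(m)=\nu^nI(\Theta\gamma)$.

The $l$-th term of $\Theta\gamma$ has height at most $C-2\pi|l|$ and coefficients $O(e^{C|l|})$. A sufficiently long finite truncation therefore satisfies (2.9).

**Step 3. A deformation lemma.** We first choose $R$. Suppose that $|r|=R$, that all $z_j\ne1$, and that
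$$h_l\ge-B-2,\qquad\partial_sh_l=0,\qquad\partial_rh_l=-\mu r\quad(\mu\ge0).\tag{2.10}$$
By (2.5), $\mu R^2\le B+n+2$, so $|\partial_rh_l|=O(1/R)$. Then $z$ solves (2.4) for a real parameter within $O(1/R)$ of $\vartheta$. By genericity such solutions lie in a fixed compact set. We can thus choose $R$ so large that (2.10) never occurs and all critical points have $|r|<R$.

Fix $\lambda\ge-B-2$. For each critical point of height $\lambda$ choose a small descending $n$-disc on its sheet. Let $\mathcal D$ be the sum of $\mathcal C^\lambda$ and the chains in these discs. For open $O\subset X$, write $\mathcal Q_\epsilon(O)=\mathcal C^{\lambda+\epsilon}(O)/\mathcal D(O)$, using chains supported in $O$. We claim that
$$\varinjlim_{\epsilon\to0}H^*(\mathcal Q_\epsilon(X))=0.\tag{2.11}$$

Barycentric subdivision gives a Mayer–Vietoris spectral sequence for each finite open cover of $X$. A presheaf with zero stalks on a compact Hausdorff space has zero Čech cohomology. Passing to the limit over covers, it suffices to prove the following local statement.

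*Every neighborhood $O_1$ of a point $p\in X$ contains a neighborhood $O$ such that $\mathcal Q_\epsilon(O)\to\mathcal Q_\epsilon(O_1)$ is zero on homology for all small $\epsilon$.*

*Case 1: some $z_j$ equals $1$ at $p$.* Near $p$, on every sheet,
$$\partial h_l/\partial s_j=\log|1-z_j|-2\pi(Qr)_j\le-1.$$
Take a product neighborhood $O$ in which $s_j\in[0,\delta)\cup(1-\delta,1]$. The chains with $s_j<\delta$ form a subcomplex. The quotient by it is acyclic: slide $s_j$ up to $1$. The subcomplex maps to zero in the homology of $\mathcal Q_\epsilon(O_1)$: translate $s_j$ by $\delta$, which lowers heights by at least $\delta\ge\epsilon$. Both homotopies lower heights and respect the relations (2.7) in the other coordinates.

*Case 2: no $z_j$ equals $1$ at $p$.* Then $r_j\neq0$ whenever $s_j\in\mathbb Z$. For small $O$ and $\epsilon$, the lower of the two terms in (2.7) vanishes in $\mathcal Q_\epsilon(O)$. The relations then simply glue the orthants at $p$ into copies of $O$. On each copy the functions $h_l$ join into one real-analytic function $\tilde h$, the continuation of some $\operatorname{Re}f_l$. The homology of $\mathcal Q_\epsilon(O)$ is the direct sum, over these copies, of the homologies of the pairs
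$$\big(\{\tilde h<\lambda+\epsilon\},\ \{\tilde h<\lambda\}\cup\text{discs}\big).$$

For large $|l|$ we have $\partial_r\tilde h=-2\pi l+O(1)$. If $|r(p)|<R$, a short translation of $r$ in the direction $l/|l|$ pushes the first set into $\{\tilde h<\lambda\}$, uniformly in $l$. If $|r(p)|=R$, only sheets with $|l\cdot r|\le C$ somewhere on $O$ contribute. For these, the direction $l/|l|-r(p)/2R$ points into the ball and works in the same way.

Finitely many copies remain, and only those with $\tilde h(p)=\lambda$ matter. If $p$ is not critical, translate in a descending direction. At the boundary of the ball this direction can be chosen inward, because (2.10) is excluded. If $p$ is critical, use Morse coordinates and contract the ascending coordinates onto the disc. This proves (2.11).

**Step 4. Conclusion.** Let $\lambda$ be the infimum of the $\lambda'\ge-B-2$ such that $\gamma'$ is a boundary plus a chain in $\mathcal C^{\lambda'}$. If $\lambda<-B-1$, then (a) holds.

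Otherwise, the class of $\gamma'$ in $H_n(\mathcal C/\mathcal D)$ comes from $H_n(\mathcal Q_\epsilon(X))$ for every $\epsilon>0$. By (2.11) every cohomology class vanishes on it, so it is zero. The group $H_n(\mathcal D/\mathcal C^\lambda)$ is spanned by the discs. Hence, modulo boundaries and $\mathcal C^\lambda$, the chain $\gamma'$ is a linear combination of descending discs. This combination is nonzero, by the definition of $\lambda$ and compactness of finite chains.

Now (2.2) and the saddle point formula, with parameter $m/\nu$, give (b). ∎

## 3. Two estimates for difference equations

Consider functions $F=F_N:\mathbb Z^d\to\mathbb C$ with $|F(\mu)|\le C_Ne^{C|\mu|/N}$. In this section $|\mu|$ is the $\ell^1$ norm. Let $W_k$ be multiplication by $e^{2\pi i\mu_k/\nu}$, and let $T_k$ be the shift $\mu_k\mapsto\mu_k+1$.

A *tame operator* is a sum $\sum c_{\lambda,v}(N)W^\lambda T^v$ over a fixed finite set, with coefficients that converge as $N\to\infty$. Its *symbol* is the limiting commutative Laurent polynomial. Symbols are multiplicative. We assume:

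**(H)** $F$ is annihilated by finitely many tame operators whose symbols define a variety $L\subset(\mathbb C^*)^{2d}$ that is finite over the $W$-torus.

**Lemma 3.1.** There are constants $K,R_0$ such that, for large $N$, the supremum
$$F^\sharp(\mu)=\sup_{\mu'}e^{-K|\mu'-\mu|}|F(\mu')|$$
is attained at a point with $|\mu'-\mu|\le R_0$.

*Proof.* Each $T_k^{\pm1}$ is integral over $\mathbb C[W^{\pm1}]$ modulo the symbols. So for each $k$ and each sign, $F$ is annihilated by a tame operator with symbol $1+\sum_{l=1}^{r}p_l(W)T_k^{\pm l}$.

We may assume $F\ne0$. Let $\mu'$ attain the supremum, and suppose $|\mu'_k-\mu_k|\ge r$. Apply at $\mu'$ the equation whose shifts point toward $\mu$. This gives
$$|F(\mu')|\le\big(Ce^{-K}+o(1)e^{CK}\big)|F(\mu')|,$$
which is impossible if $K$ is large and then $N$ is large. ∎

The function $\log F^\sharp$ is $K$-Lipschitz. If $\mathbf A$ is a product of $p$ operators from a fixed finite set of tame operators, then clearly
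$$|\mathbf AF(\mu)|\le C^pF^\sharp(\mu).\tag{3.1}$$
The next lemma is a converse.

**Lemma 3.2.** Let $\theta_0\in\mathbb R^d$. Let $A_1,\dots,A_n$ be tame operators whose symbols do not vanish on the fiber of $L$ over $e^{2\pi i\theta_0}$. There are $C,\delta_0>0$ with the following property. If $N$ is large, $\mathbf A$ is a product of $p$ of these operators, $1\le p\le\delta_0\nu$ and $|\mu/\nu-\theta_0|\le\delta_0$, then
$$F^\sharp(\mu)\le C^p\max_{|\mu'-\mu|\le Cp}|\mathbf AF(\mu')|.$$

*Proof.* By the Nullstellensatz there are tame operators $B_j,E_j,E_j'$ with
$$1=B_jA_j+E_j,\qquad E_jF=E'_jF,$$
where the symbol of $E_j'$ vanishes identically in $T$ at $W=e^{2\pi i\theta_0}$.

Write operators as $P=\sum_vP_v(\theta)T^v$, where $\theta=\mu/\nu$ and the $P_v$ are trigonometric polynomials. Let $\deg P$ be the largest $|v|$ that occurs. For $\rho\le1$, let $\|P\|_\rho$ be the sum of the suprema of the $|P_v|$ on the complex polydisc of radius $\rho$ about $\theta_0$. Left multiplication by $A_j$ or $B_j$ multiplies this norm by at most $C$, at the cost of decreasing $\rho$ by $C/\nu$.

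For $E_j$ we use the identity $E_jPF=([E_j,P]+PE_j')F$. Cauchy's estimate gives, for every large constant $C_1$,
$$\|[E_j,P]+PE_j'\|_{\rho-C_1/\nu}\le C\Big(\frac1{C_1}+\rho+\frac{\deg P}\nu+o(1)\Big)\|P\|_\rho.$$
Given $\epsilon>0$, choose $C_1$ large, then $\rho$ small, then $\delta_0$ small. Let $\mathbf w$ be a word of length at most $3p$ in the $A_j,B_j,E_j$ containing $p$ letters $E_j$. Applying the estimates letter by letter, we get $\mathbf wF=PF$ with $\deg P\le Cp$ and $\|P\|_{\rho/2}\le(C\epsilon)^p$. Hence, for $|\mu/\nu-\theta_0|\le2\delta_0$,
$$|\mathbf wF(\mu)|\le(C\epsilon)^pF^\sharp(\mu),\tag{3.2}$$
with $C$ independent of $\epsilon$.

Write $\mathbf A=A_{j_p}\cdots A_{j_1}$ and $F_l=A_{j_l}\cdots A_{j_1}F$. Then
$$F_{l-1}=B_{j_l}F_l+E_{j_l}F_{l-1}.$$
Expand $F=F_0$ repeatedly by this rule. Stop expanding a term when it reaches $F_p$ or has acquired $p$ letters $E$. There are at most $4^p$ terms, so (3.2) gives
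$$|F(\mu)|\le C^p\max_{|\mu'-\mu|\le Cp}|\mathbf AF(\mu')|+(4C\epsilon)^pF^\sharp(\mu).$$
Apply this at the maximizing point of Lemma 3.1, where $|F|=F^\sharp$, and take $4C\epsilon\le\frac12$. ∎

## 4. Proof of Theorem B

### 4.1. The Laurent phenomenon

Extend the skew form to $\hat\Gamma=\Gamma\oplus\Gamma^*$ by $\langle\mu,\lambda\rangle=\mu(\lambda)$ and $\langle\mu,\mu'\rangle=0$, for $\lambda\in\Gamma$ and $\mu,\mu'\in\Gamma^*$. Let $\mathcal T$ be the quantum torus of $\hat\Gamma$, with $X^\lambda X^{\lambda'}=q^{\langle\lambda,\lambda'\rangle}X^{\lambda+\lambda'}$.

The algebra $\mathcal T$ acts on the vector space $\mathcal A$. For $\lambda\in\Gamma$, let $U^\lambda$ act by left multiplication. For $\mu\in\Gamma^*$, let $U^\mu$ be the automorphism $U^\lambda\mapsto\zeta^{\mu(\lambda)}U^\lambda$.

Define characters $\chi_j$ of $\hat\Gamma$ by
$$\chi_j=\chi_{j-1}\,y_j^{\langle\gamma_j,\cdot\rangle},\qquad\chi_0|_\Gamma=\chi,\qquad\chi_n|_{\Gamma^*}=1,$$
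and put $\rho_j(X^\lambda)=\chi_j(\lambda)U^\lambda$. Let $\Psi_j=\psi_j(U^{\gamma_j})$. If $s=\langle\gamma_j,\lambda\rangle\ge0$, then (1.2) gives
$$\Psi_j\,\rho_j(X^\lambda)\,\Psi_j^{-1}=\rho_{j-1}\Big(X^\lambda\prod_{l=1}^s(1+q^{2l-1}X^{\gamma_j})\Big).\tag{4.1}$$
So $\Psi_j$ implements the quantum mutation of Fock–Goncharov [FG]; compare [BL, IY].

Let $f_1,\dots,f_d\in\Gamma^*$ be dual to the $e_k$. Complete them to a basis of $\hat\Gamma$ by a basis of $\Gamma^\perp$, which we regard as frozen. Write $e_k=\sum_lB_{lk}f_l$. Since $\langle f_l,e_k\rangle=\delta_{lk}$, these data form a compatible pair in the sense of Berenstein–Zelevinsky [BZ], up to their convention $q\leftrightarrow q^{-1}$.

Under mutation at $k$, replace $f_k$ by $f_k'=-f_k+\sum_l[-B_{lk}]_+f_l$. This preserves the relations $\langle f_l,e_k\rangle=\delta_{lk}$ and mutates the matrix $B$. By (4.1), conjugation fixes the other $X^{f_l}$ and sends $X^{f'_k}$ to $X^{f_k'}+X^{f_k'+e_k}$. This is the quantum exchange relation.

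The quantum Laurent phenomenon [BZ] says that every quantum cluster variable lies in $\mathcal T$, with coefficients in $\mathbb Z[q^{\pm1}]$. By induction on the exchange relations we obtain the following statement.

**(L)** Let $\mu\in\Gamma^*$ belong to the dual of the basis of $\Gamma$ obtained after $j$ mutations. Then
$$\Psi_1\cdots\Psi_j\,\rho_j(X^\mu)\,(\Psi_1\cdots\Psi_j)^{-1}=\rho_0(P)$$
for a Laurent polynomial $P$ over $\mathbb Z[q^{\pm1}]$ that is independent of $N$ and $x$.

Indeed, $P$ is a cluster variable times a frozen monomial. It is $X^\mu$ times a Laurent polynomial supported on $\Gamma$. It stays nonzero at $q=\pm1$, where mutation is a birational change of commuting variables.

We use two families of these polynomials.

- Let $P_1,\dots,P_d$ be those for the final dual basis. Since $\rho_n(X^\mu)$ fixes $1\in\mathcal A$, we have $\rho_0(P_k-1)\Pi_N=0$.
- Let $\beta_j\in\Gamma^*$ be dual to the basis vector $-\gamma_j$ created at step $j$, and let $A_j$ be the corresponding polynomial.

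For $q=\pm1$ let $L_{\pm}$ be the closed subvariety $\{P_1=\dots=P_d=1\}$ of the $2d$-dimensional torus. It is a graph over a nonempty open subset of a $d$-dimensional torus. So it is smooth and irreducible of dimension $d$, and no $A_j$ vanishes identically on it. The variety $L_+$ contains $\mathcal X$ as an open subset, on which $X^\mu=\prod_j(1+Y_j)^{\mu(\gamma_j)}$.

### 4.2. A polarization

Choose an integral bilinear form $b$ on $\Gamma$ with
$$b(\lambda,\lambda')-b(\lambda',\lambda)=\langle\lambda,\lambda'\rangle$$
and with all $b(e_k,e_k)$ odd. Mutation preserves the parity condition, so all $b(\gamma_j,\gamma_j)$ are odd. The vectors $\lambda^\flat=\lambda-b(\lambda,\cdot)$ form a Lagrangian complement $\Gamma^\flat$ to $\Gamma^*$.

We choose $b$ so that $L_+$ and $L_-$ are finite over the torus with coordinates $X^{\lambda^\flat}$. This is possible for the following reason. The logarithmic limit sets of $L_\pm$ lie in finitely many $d$-dimensional subspaces [Be]. Each $d$-dimensional subspace of a $2d$-dimensional symplectic space has a Lagrangian complement. As $b$ varies, the annihilators of the $\Gamma^\flat$ are Zariski dense in the Lagrangian Grassmannian. So for suitable $b$ the annihilator is transverse to all these subspaces. The projections are then proper, hence finite.

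On $\mathcal X$ the projection is
$$\mathsf w(x)(\lambda)=x(\lambda)\prod_j(1+Y_j)^{-b(\lambda,\gamma_j)}.$$
Given $x\in\mathcal X$, choose $\varpi\in\Gamma^*\otimes\mathbb C$ and $\kappa\in\mathbb C^n$ with
$$e^{2\pi ia\varpi}=\mathsf w(x),\qquad e^{-2\pi ia\kappa_j}=1+Y_j,\qquad\operatorname{Re}\kappa_j\ge1.$$
We use the roots
$$y_j=e^{-2\pi i(\kappa_j+1)/\nu},\qquad\chi(\lambda)=e^{2\pi i\varpi(\lambda)/\nu}\prod_jy_j^{b(\lambda,\gamma_j)}.$$

Define a functional on $\mathcal A$ by $\ell(U^\lambda)=q^{b(\lambda,\lambda)}$. A direct calculation gives $\ell\circ U^{\lambda^\flat}=\ell$. For $u\in\mathcal A$ and $\mu\in\Gamma^*$ put $\hat u(\mu)=\ell(\rho_0(X^\mu)u)$. Under this transform, $\rho_0(X^\mu)$ becomes $T^\mu$, and $\rho_0(X^{\lambda^\flat})$ becomes $e^{2\pi i\varpi(\lambda)/\nu}W^\lambda$.

Thus the $P_k$ and $A_j$ become tame operators, which depend on $x$ only through $\varpi$. The function $\hat\Pi_N$ satisfies (H), with $L=L_\pm$ according to the sign $(-1)^a$.

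### 4.3. The exponential sum

For $J\in\mathbb Z^n$ put
$$Z(J)=\ell\Big(\prod_jy_j^{J_j}\psi_j(\zeta^{J_j}U^{\gamma_j})\Big),$$
and write $\iota\mu=(\mu(\gamma_j))_j$. For $p\in\mathbb Z_{\ge0}^n$, (L) gives
$$\rho_0(A_1^{p_1}\cdots A_n^{p_n})\Pi_N=\Psi_1\rho_1(X^{p_1\beta_1})\cdots\Psi_n\rho_n(X^{p_n\beta_n})\cdot1.$$
Move the automorphisms to the right, where they fix $1$. We obtain
$$(A_1^{p_1}\cdots A_n^{p_n}\hat\Pi_N)\Big(\mu-\sum_jp_j\beta_j\Big)=Z(\iota\mu+Hp).\tag{4.2}$$
Here $H_{lj}=-\beta_j(\gamma_l)$ for $j\ge l$ and $H_{lj}=0$ otherwise. The matrix $H$ is unitriangular. So powers of the $A_j$ move $J$ through a cone of full dimension.

Write $\psi_j(w)=\sum_{k\bmod N}d_j(k)w^{-k}$. Equation (1.2) gives
$$d_j(k)=d_j(0)\,(y_j/\xi_j)^k\,q^{-k^2}\prod_{l=0}^{k-1}(1-y_j^{-1}\zeta^l).$$
Comparison of Riemann sums with $\int\log|1-e^{2\pi it}|\,dt$ shows that $\max|\psi_j|$ and the maximum modulus of the last product are both $e^{\nu v_3/2\pi+o(\nu)}$. By Parseval's identity, $|d_j(0)|=e^{o(\nu)}$.

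Define
$$Q_{jj}=b(\gamma_j,\gamma_j)-1,\qquad Q_{lj}=Q_{jl}=b(\gamma_l,\gamma_j)\ \ (l<j),\qquad c_j=\sum_lQ_{jl}-\varpi(\gamma_j).$$
The diagonal of $Q$ is even, and our choice of roots gives $y_j/\xi_j=e^{2\pi i(c+Q\kappa)_j/\nu}$. When $Z(J)$ is expanded, the powers of $q$ combine to $q^{k\cdot Qk}=e^{\pi ik\cdot Qk/\nu}$. Comparing terms by means of (2.1), and using (2.3), we get
$$Z(J)=C_N\,\zeta^{-\sum_jJ_j}\,S^\kappa(c-J),\qquad|C_N|=e^{o(\nu)},\tag{4.3}$$
with $C_N$ independent of $J$. The summand is periodic because the $d_j$ are.

Finally, let $W\in\operatorname{Hom}(\Gamma,\mathbb C^*)$. Make the substitution
$$z_j=(1+Y_j)^{-1},\qquad x(\lambda)=W(\lambda)\prod_jz_j^{-b(\lambda,\gamma_j)}.$$
It turns the equations $G_j(z)=W(\gamma_j)$ into (1.1). So their solutions correspond to the points $x\in\mathcal X$ with $\mathsf w(x)=W$. They are nondegenerate if $W$ is a regular value of $\mathsf w$, and their heights are
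$$h(z)=-\frac1{2\pi}\sum_jD(-Y_j)\le\frac V{2\pi}.\tag{4.4}$$

### 4.4. Active solutions do not escape

Let $S$ be a fixed linear combination of the sums $S^\kappa$ attached to points of one fiber of $\mathsf w$, all with the same $\varpi$. Put
$$F(\mu)=\zeta^{-\sum_j\mu(\gamma_j)}S(c-\iota\mu).$$
By linearity $F$ satisfies (H), and
$$\Big|(A_1^{p_1}\cdots A_n^{p_n}F)\Big(\mu-\sum_jp_j\beta_j\Big)\Big|=|S(c-\iota\mu-Hp)|.\tag{4.5}$$

Call $\theta_0\in\mathbb R^d$ *good* if the following hold.

1. The symbols of the $A_j$ do not vanish on the fiber of $L$ over $e^{2\pi i\theta_0}$.
2. The fiber of $L_+$ over $e^{2\pi i\theta_0}$ is unramified and lies in $\mathcal X$.
3. There are a ball $O_0$ about $\theta_0$, a closed ball $O\subset(0,\infty)^n$ with center $\eta_0$, and $\delta_1>0$ such that $\vartheta=-\iota\theta-\delta H\eta$ is generic for all $(\theta,\eta,\delta)\in O_0\times O\times(0,\delta_1)$.

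Good points are dense. The first two conditions exclude a proper algebraic subset. For the third, the set of nongeneric $(\theta,\eta,\delta)$ with $\delta>0$ has empty interior. In each bounded box it is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$, because $D$ is. The frontier of a definable set has smaller dimension than the set [DM]. So the closure of the nongeneric set meets $\{\delta=0\}$ in a nowhere dense set.

Fix a good $\theta_0$. The branches of (2.4) are single valued on $O_0\times O\times(0,\delta_1)$, and the alternative in Proposition 2.1 and the active set are constant there. After shrinking $O_0$ and $\delta_1$, each solution at $\vartheta=-\iota\theta_0$ continues to exactly one branch. Call these branches *regular*.

**Proposition 4.1.** Let $u\in[-\infty,\infty]$ be any subsequential limit of $\nu^{-1}\log F^\sharp(\lfloor\nu\theta_0\rfloor)$. In case (a), $u\le-B$. In case (b), every active branch is regular and has height $u$ at $\vartheta=-\iota\theta_0$.

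*Proof.* Apply Lemma 3.2 and (4.5) with $p=\lfloor\nu\delta\eta_0\rfloor$, for small fixed $\delta$. In case (a) this gives $u\le-B+C\delta$, and we let $\delta\to0$.

In case (b), let $h(\theta,\eta,\delta)$ be the active height. The same argument gives a point $\theta_\delta$ with
$$|\theta_\delta-\theta_0|\le C\delta,\qquad h(\theta_\delta,\eta_0,\delta)\ge u-C\delta.$$
Since $H$ is invertible over $\mathbb Z$ and $O$ lies in the open positive cone, (3.1) and (4.5) bound $S$ at all lattice points near the given parameters. Hence
$$h(\theta_\delta,\eta,\delta)\le u+C\delta\qquad\text{for all }\eta\in O.$$
In particular $u$ is finite. For a large constant $C'$, independent of $\delta$, the function
$$\eta\mapsto h(\theta_\delta,\eta,\delta)-C'\delta|\eta-\eta_0|^2$$
has its maximum at an interior point $\eta_\delta$ of $O$. At this point $h=u+O(\delta)$ and $\partial_\eta h=O(\delta)$.

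By (2.6), on each active branch $\partial_\eta h=-\delta H^{T}(\log|z_j|)_j$. So the $\log|z_j|$ stay bounded at $(\theta_\delta,\eta_\delta,\delta)$ as $\delta\to0$. By (2.4), so do the $\log|1-z_j|$. A subsequence therefore converges to a solution at $-\iota\theta_0$ of height $u$. By local uniqueness the branch is regular. ∎

*Proof of Theorem B(1).* Take $S=S^\kappa$. By Proposition 4.1 and (4.4),
$$\limsup\nu^{-1}\log F^\sharp(\lfloor\nu\theta_0\rfloor)\le V/2\pi$$
for a dense set of $\theta_0$. By the Lipschitz property this holds uniformly on $[0,a]^d$. Fourier inversion on $\Gamma/N\Gamma$ and (4.3) give
$$\|\Pi_N(x)\|=e^{o(\nu)}\max_{\mu\in[0,N)^d}|F(\mu)|.\tag{4.6}$$
This proves the bound. ∎

### 4.5. The lower bound

**Lemma 4.2.** The function $\mathsf D=-\sum_jD(-Y_j)$ extends smoothly to $L_+$. It attains the value $V$ at a point all of whose $2d$ coordinates have modulus one.

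*Proof.* By complex conjugation, $\sup\mathsf D=V$. Write the logarithmic coordinates as
$$\mathbf r+i\mathbf s=(\xi,\tau)=\Big(\log x,\ \sum_j\log(1+Y_j)\,\gamma_j\Big).$$
From $dD(z)=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z$ and (1.1) we get $d\mathsf D=\Omega(\mathbf r,d\mathbf s)$, where $\Omega$ is the constant symplectic form
$$\Omega\big((\xi,\tau),(\xi',\tau')\big)=\xi'(\tau)-\xi(\tau')-\langle\tau,\tau'\rangle.$$
This 1-form is smooth on $L_+$, so $\mathsf D$ extends. It is closed, so $L_+$ is Lagrangian.

Choose a Euclidean product with $\Omega(v,v')=(\mathsf jv,v')$, where $\mathsf j$ is orthogonal and $\mathsf j^2=-1$. For $0<\epsilon<1$, the function $\mathsf D-\frac\epsilon2|\mathbf r|^2$ attains its maximum on the closed variety $L_+$. At that point, every tangent vector $v$ satisfies $\operatorname{Im}\Omega(\mathbf r+i\epsilon\mathsf j\mathbf r,v)=0$. The tangent space is a complex Lagrangian, so it contains $v_0=\mathbf r+i\epsilon\mathsf j\mathbf r$.

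Along a holomorphic curve with velocity $v_0$, the Laplacian of our function is
$$2\Omega(\operatorname{Re}v_0,\operatorname{Im}v_0)-\epsilon|v_0|^2=\epsilon(1-\epsilon^2)|\mathbf r|^2.$$
At a maximum this forces $\mathbf r=0$. So $\mathsf D-\frac\epsilon2|\mathbf r|^2\le\max_{\mathbf r=0}\mathsf D$ everywhere. Let $\epsilon\to0$. ∎

*Proof of Theorem B(2).* Let $r$ be the degree of $\mathsf w$. Fix a fiber consisting of $r$ distinct points $x_1,\dots,x_r\in\mathcal X$, and let $\mathcal V\cong\mathbb C^r$ be the space of formal linear combinations of their sums. Fix a good $\theta_0$.

The function $F$ attached to $x_l$ satisfies
$$F(\mu+N\mu')=\prod_j(1+Y_j(x_l))^{\mu'(\gamma_j)}F(\mu).$$
These $r$ multiplier characters are distinct, because together with $\mathsf w(x_l)$ they determine $x_l$. So each term of a linear combination can be recovered from finitely many translates of that combination. Also $\|\Pi_N\|\ge1$, since its determinant on $\mathcal A$ has modulus one. By (4.6) and the Lipschitz property, all nonzero $S\in\mathcal V$ have $u\ge-B_0$ for one constant $B_0$. Taking $B>B_0$ excludes case (a).

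At a fixed point of $O_0\times O\times(0,\delta_1)$, filter $\mathcal V$ by active height. The coefficients $a_\sigma$ embed each graded piece in the space of functions on the regular branches of that height. There are exactly $r=\dim\mathcal V$ regular branches. Hence every regular branch is active for some $S\in\mathcal V$.

The finite projection from $L_+$ is open. By Lemma 4.2 we may therefore choose $\theta_0$ so that some regular branch has limiting height arbitrarily close to $V/2\pi$. Proposition 4.1 and Lemma 3.1 now give
$$\liminf\ \max_lv_N(x_l)\ge V,\qquad v_N:=\frac{2\pi}\nu\log\|\Pi_N\|.$$

Locally $\Pi_N$ can be chosen holomorphic in $x$. So the $v_N$ are plurisubharmonic. They are nonnegative and locally uniformly bounded. Every subsequence thus has a further subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function $v$, with $\limsup v_N\le v$ everywhere and equality almost everywhere [Hö, Theorem 4.1.9].

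By part (1), $v\le V$. We have just shown that $v(x_l)=V$ for some $l$. Since $\mathcal X$ is connected, the maximum principle gives $v\equiv V$. ∎

## 5. Flip sequences and simplicial volume

Let $\Sigma$ now denote a compact connected oriented surface with nonempty boundary and negative Euler characteristic. Let $\varphi$ be an orientation-preserving mapping class. We use two kinds of triangulation $\tau$:

- **(P)** ideal triangulations of the interior of $\Sigma$;
- **(M)** triangulations whose vertices are marked points on $\partial\Sigma$, at least one on each component. In this case $\varphi$ fixes $\partial\Sigma$ pointwise.

The interior edges give the basis of $\Gamma$, and flips are mutations [FST]. In a self-folded triangle one first replaces the vector of the inner edge by its sum with the vector of the enclosing loop.

Fix a flip sequence from $\tau$ to $\varphi\tau$. Its translates under $\varphi$ concatenate to a sequence from $\tau$ to $\varphi^k\tau$. Let $V_k$ be the constant $V$ of that sequence.

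**Lemma 5.1.** We have $\limsup V_k/k\le\operatorname{Vol}(M_\varphi)$. In case (P), if $\varphi$ is pseudo-Anosov, then also $V_k\ge k\operatorname{Vol}(M_\varphi)$.

*Proof.* Let $\mathcal P$ be the set of vertices of the lift of $\tau$ to the universal cover, and let $\mathcal P_\infty$ be the set of boundary components of that cover. In case (P) these sets coincide. Let $C_*(\mathcal P)$ be the $\pi_1\Sigma$-coinvariants of the complex of real alternating chains on $\mathcal P$, with the $\ell^1$ norm. The class $\varphi$ acts on it isometrically. The tetrahedra of the flips form a chain $z$ with $\partial z=(\varphi-1)[\tau]$.

A point $x\in\mathcal X$ is a system of shear coordinates. It determines a representation $\pi_1\Sigma\to PSL_2(\mathbb C)$ and an equivariant map $\mathcal P\to\mathbb{CP}^1$, for which $-Y_j$ is the cross-ratio of the $j$-th tetrahedron. Signed volume pulls back to a cocycle $\operatorname{vol}_x$ of norm at most $v_3$. For the $k$-fold sequence,
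$$\sum_jD(-Y_j)=\pm\operatorname{vol}_x(z+\varphi z+\dots+\varphi^{k-1}z).\tag{5.1}$$
In case (M), extend the map to $\mathcal P\sqcup\mathcal P_\infty$ by choosing fixed points of the peripheral holonomies.

It suffices to find, for each $\epsilon>0$, chains independent of $x$ and $k$ with
$$z=z'+\partial w+(\varphi-1)y,\qquad\|z'\|_1\le\|M_\varphi,\partial M_\varphi\|+\epsilon.\tag{5.2}$$
Indeed, the modulus of (5.1) is then at most $v_3(k\|z'\|_1+2\|y\|_1)$.

In case (M), the prism homotopy shows that $z$ agrees with its image under $\mathcal P\to\mathcal P_\infty$ modulo boundaries and the image of $\varphi-1$. So we may work in $C_*(\mathcal P_\infty)$.

Choose a $\pi_1M_\varphi$-equivariant map of sets $\widetilde M_\varphi\to\mathcal P_\infty$ that sends each boundary component to the corresponding point. Applying it to vertices gives a norm non-increasing chain map $\mathsf p$ from the relative singular chains of $(\widetilde M_\varphi,\partial\widetilde M_\varphi)$ to the alternating chains on $\mathcal P_\infty$ of degree at least one.

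Both complexes are free over $\mathbb R[\pi_1\Sigma]$. Both have homology only in degree one, equal to $\ker(\mathbb R\mathcal P_\infty\to\mathbb R)$, and $\mathsf p$ induces the identity there. So $\mathsf p$ is a $\pi_1\Sigma$-equivariant homotopy equivalence. Consequently $H_3(C_*(\mathcal P_\infty))=0$. Also $[\tau]$ represents the image of $[\Sigma,\partial\Sigma]$.

Lift a relative fundamental cycle of $M_\varphi$, of norm within $\epsilon$ of the infimum, to a chain $\tilde z$ in the infinite cyclic cover. Then $\partial\tilde z=(\varphi-1)s$, where $s$ represents $[\Sigma,\partial\Sigma]$ after a choice of sign. Write $\mathsf p(s)=[\tau]-\partial y$. The chain $z-\mathsf p(\tilde z)-(\varphi-1)y$ is a cycle, hence a boundary. This is (5.2).

If $\varphi$ is pseudo-Anosov, the hyperbolic structure embeds $\mathcal P_\infty$ in $\mathbb{CP}^1$. This gives a periodic point of $\mathcal X$ with $|\operatorname{vol}_x(z)|=\operatorname{Vol}(M_\varphi)$ [NY]. ∎

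## 6. Proof of Theorem A

Write $\operatorname{rad}$ for the spectral radius. Replacing $q$ by $q^{-1}$ amounts to complex conjugation and does not affect the estimates below.

### 6.1. Part (3)

Take $a=2$. By [BWY1, §3], $\Lambda=\Lambda_{\varphi,N}$ agrees, up to conjugation and a phase, with the intertwiner of an irreducible representation of the Chekhov–Fock algebra. In this representation the $N$-th powers of the generators are the periodic edge weights $x\in\mathcal X$.

The representation is $X^\lambda\mapsto\chi(\lambda)U^\lambda$ followed by an irreducible $*$-representation of $\mathcal A$. Each $\gamma_j$ pairs with some vector to $\pm1$ or $\pm2$, and $N$ is odd. So all $N$-th roots of unity have equal multiplicity as eigenvalues of $U^{\gamma_j}$, and $|\det\Psi_j|=1$.

Let $\Pi$ be the product for the $k$-fold flip sequence. By (4.1), $\Pi^{-1}\Lambda^k$ intertwines two irreducible representations whose generators are multiples of unitaries. By Schur's lemma and the determinant condition it is unitary. Therefore
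$$|\operatorname{Tr}\Lambda|\le N^d\operatorname{rad}\Lambda\le N^d\|\Pi\|^{1/k}.$$
Theorem B bounds the growth rate by $V_k/k$. Let $k\to\infty$ and apply Lemma 5.1. ∎

### 6.2. Marked points on the boundary

Parts (1) and (2) concern the trivial character. We make it admissible by adding marked points on the boundary. A *loop* is an edge whose two endpoints coincide.

**Lemma 6.1.** Suppose $\varphi$ fixes $\partial\Sigma$ pointwise. If there are sufficiently many marked points on each boundary component, then some triangulation $\tau$ is joined to $\varphi\tau$ by flips through triangulations without loops.

*Proof.* Start from a triangulation with one vertex on each boundary component. Replace each interior arc by two parallel copies. Spread each vertex into an interval containing all the marked points of its component, and attach the arc ends to distinct marked points. The resulting arc system cuts $\Sigma$ into one strip for each original arc and one region for each original triangle.

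Each piece is a polygon with distinct vertices. So is the union of a strip with its two adjacent regions, which are distinct because there are no self-folded triangles. Any two triangulations of such a polygon are joined by flips, and none contains a loop.

Retriangulating these polygons lets us slide an arc end to an adjacent free marked point. After enough free points have been moved into the relevant corners, it also lets us realize a flip of the original triangulation. Flips connect the original triangulation to its image under $\varphi$, so the lemma follows. ∎

Fix such a flip sequence. Let $\mathrm{Sk}$ be Muller's skein algebra of the marked surface, at a Kauffman parameter $A$ with $(A^{1/2})^N=1$ and $A^2=q^{\pm1}$. We use the following facts.

- Inverting the arcs of $\tau$ embeds $\mathrm{Sk}$ in a quantum torus $\mathcal T_\tau$. Flips are quantum cluster mutations, and the compatibility constant is $4$, which corresponds to $A^4=\zeta^{\pm1}$ [Mu].
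- The Chebyshev–Frobenius map embeds the skein algebra at $A^{1/2}=1$ in the center of $\mathrm{Sk}$. It sends an arc $\alpha$ to $\alpha^N$ and a simple closed curve to its $N$-th Chebyshev polynomial [BW, LP].

Let $x$ be a character of this classical skein algebra, independent of $N$. Assume that $x$ is $\varphi$-invariant and nonzero on all arcs of the flip sequence. Put
$$\mathcal M_x=\mathcal T_\tau/(\alpha^N-x(\alpha):\alpha\in\tau).$$
This is the quotient of $\mathrm{Sk}$ by the central character $x$, so $\varphi$ acts on it.

**Proposition 6.2.** $\ \limsup\frac\pi\nu\log\operatorname{rad}(\varphi|\mathcal M_x)\le\operatorname{Vol}(M_\varphi)$.

*Proof.* Rescale the arcs of $\tau$ to have order $N$, and declare them unitary. This makes $\mathcal M_x$ a $C^*$-algebra, and the exchange matrix gives a $*$-homomorphism $\mathcal A\to\mathcal M_x$. The induced character of $\Gamma$, again denoted $x$, lies in $\mathcal X$, because $1+Y_j$ is a nonzero monomial times the value of the $j$-th new arc.

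Let $\Pi$ be the product for the $k$-fold sequence. As in §4.1, formula (4.1) and the exchange relations show that $\Pi^{-1}\varphi^k(\alpha)\Pi$ is a multiple of a unitary monomial for each $\alpha\in\tau$. Its $N$-th power is $x(\alpha)$. So $\operatorname{Ad}(\Pi)^{-1}\circ\varphi^k$ sends the unitary generators to unitaries, and is a $*$-automorphism. Hence
$$\|\varphi^k\|\le\|\Pi\|\,\|\Pi^{-1}\|.$$
By (1.2), $(\Pi_N(x)^{-1})^*$ is, up to a phase, the image of $\Pi_N(\bar x)$ under $U^\lambda\mapsto U^{-\lambda}$. So Theorem B bounds both factors. Take $k$-th roots and apply Lemma 5.1. ∎

### 6.3. Part (1)

Take $a=2$ and write $M=M_\varphi$ with connected fiber $\Sigma$. Let $\mathcal H_c$ be the $SO(3)$ TQFT space [BHMV] at Kauffman parameter $e^{\pi i/N}$, with boundary colors $c$. Let $\Lambda_c$ be the action of $\varphi$. Up to a factor independent of $N$,
$$TV_N(M;e^{2\pi i/N})=\sum_{c=\varphi(c)}|\operatorname{Tr}\Lambda_c|^2.$$
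This follows from the expression of $TV_N$ as the squared norm of the TQFT vector of $M$ [DKY] and the TQFT trace formula; see [DK2].

The number of terms and the dimensions are polynomial in $N$. Disc and annulus fibers give spaces of dimension at most one, so assume $\chi(\Sigma)<0$. It suffices to prove, uniformly in $c$, that
$$(\operatorname{rad}\Lambda_c)^2\le e^{\nu\operatorname{Vol}(M)/\pi+o(\nu)}.\tag{6.1}$$
Volume is multiplicative under covers, so we may replace $\varphi$ by a fixed power. Assume that it fixes the boundary pointwise and preserves a spin structure.

The spin structure identifies the skein algebras at $\pm e^{\pi i/N}$ equivariantly [Ba], and $A=-e^{\pi i/N}$ has order $N$. So the subalgebra $\mathrm{Sk}^\circ\subset\mathrm{Sk}$ spanned by closed curves acts on $\mathcal H_c$.

*The module is semisimple.* A pants decomposition gives a basis of $\mathcal H_c$ that is orthogonal for an invariant nondegenerate Hermitian form. A pants curve of color $l\in\{0,2,\dots,N-3\}$ has eigenvalue $-(q^{l+1}+q^{-l-1})$, before the spin sign. These numbers are distinct. So every submodule is spanned by basis vectors, and its orthogonal complement is a complementary submodule.

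Each Dehn twist acts by a polynomial in its curve operator. Hence $\Lambda_c$ preserves each simple summand $\mathcal H$. It is an isometry of the form on $\mathcal H$, so its spectrum there is invariant under $\lambda\mapsto1/\bar\lambda$. Therefore
$$\operatorname{rad}(\Lambda_c|\mathcal H)^2=\operatorname{rad}(\varphi|\operatorname{End}\mathcal H).\tag{6.2}$$

*Choice of $x$.* Let $\mathcal Z\subset\mathrm{Sk}^\circ$ be the Frobenius image of the classical algebra of closed curves. It is the coordinate ring of the $SL_2$ character variety, and $\mathrm{Sk}^\circ$ is a finite $\mathcal Z$-module [AF]. The $N$-th Chebyshev polynomial takes the value $-2$ at all the eigenvalues above, and every simple closed curve is a pants curve or is peripheral or trivial. So $\mathcal Z$ acts through the character of a representation with values in $\{\pm1\}$. Let $\mathfrak m\subset\mathcal Z$ be its maximal ideal.

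The classical marked skein algebra embeds in the ring of functions of a representation $\rho$ and vectors $v_l\in\mathbb C^2$, one for each marked point. An arc becomes a function $\pm\det(v_l,\rho(g)v_{l'})$. Evaluate at our central representation and at pairwise independent vectors. This gives a character $x$ over $\mathfrak m$ that is nonzero on every arc with distinct endpoints. Its translates under $\varphi$ differ on $\tau$ only by signs. So after passing to a further fixed power, $x$ is $\varphi$-invariant.

*Comparison with $\mathcal M_x$.* The ring $\mathcal Z$ is integrally closed in the field of rational functions of $(\rho,v)$. Indeed, an integral element is regular, by normality. It has finitely many conjugates, so it is fixed by the connected groups that conjugate $\rho$ and translate the $v_l$.

Let $u\in\mathrm{Sk}^\circ$ map to zero in $\mathcal M_x$. The torus $\mathcal T_\tau$ is free over $\mathbb C[\alpha^{\pm N}:\alpha\in\tau]$. The characteristic polynomial of multiplication by $u$ has coefficients that are integral over $\mathcal Z$, so they lie in $\mathcal Z$. Its non-leading coefficients vanish at $x$, so they lie in $\mathfrak m$. By Cayley–Hamilton, $u$ acts nilpotently on $\mathcal H$.

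Thus $\ker(\mathrm{Sk}^\circ\to\mathcal M_x)$ maps to a nil ideal of $\operatorname{End}\mathcal H$, which is zero. So $\operatorname{End}\mathcal H$ is a $\varphi$-equivariant subquotient of $\mathcal M_x$. Proposition 6.2 and (6.2) give (6.1). ∎

### 6.4. Part (2)

The unknot is trivial, so let the fiber $\Sigma$ have genus $g\ge1$. Let $\varphi$ be the monodromy, fixing $\partial\Sigma$ pointwise. Let $\mathfrak u$ be the small quantum group of $sl_2$ at $q$. It is a factorizable ribbon Hopf algebra, since $N$ is odd. We use two known results.

- The Kerler–Lyubashenko TQFT [KL], in its form with embedded colored tangles (see [DGGPR]), is a ribbon functor to $\mathfrak u$-modules. It is defined on cobordisms between connected surfaces with one boundary component, and its framing anomaly has modulus one. On tangles in $D^2\times[0,1]$ it is the Reshetikhin–Turaev functor. It assigns to $\Sigma$ a module $\mathcal H$ of dimension $N^{3g}$, and to $\varphi$ an automorphism $\Lambda$ of $\mathcal H$.
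- The space $\mathcal H$ is an irreducible module over the stated skein algebra $\mathcal S(\Sigma)$ with one boundary arc, and conjugation by $\Lambda$ implements $\varphi$. This is due to Faitg [Fa1, Fa2]; see [Ko, Theorem 5.1].

*Reduction to a spectral radius.* In the cobordism category, the trace of the mapping cylinder of $\varphi$ is $M_\varphi$ with a 2-handle attached along $\{\mathrm{pt}\}\times S^1\subset\partial M_\varphi$. This is the open book $S^3$ with a ball removed. Insert the double braiding of $\Sigma$ with a strand colored by the $n$-dimensional simple module $V_n$. That strand runs once parallel to $\partial\Sigma$, so it becomes the long knot $K$. Applying the functor gives, up to a phase,
$$J_n(K;\zeta)\,\mathrm{id}_{V_n}=\operatorname{ptr}_{\mathcal H}\big((\Lambda\otimes1)\,c_{V_n,\mathcal H}\,c_{\mathcal H,V_n}\big),$$
where $c$ is the braiding and $\operatorname{ptr}$ is the partial quantum trace.

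Choose a $\Lambda$-invariant composition series of $\mathcal H$. A simple factor $H'$ contributes an eigenvalue of $\Lambda$ times an open Hopf link scalar. Evaluated on a highest weight vector of $V_n$, that scalar is a sum of $\dim H'$ roots of unity. Hence $|J_n(K;\zeta)|\le N^{3g}\operatorname{rad}\Lambda$.

The mirror knot has monodromy $\varphi^{-1}$ and the complex conjugate invariant. So the same bound holds with $\Lambda^{-1}$, and
$$|J_n(K;\zeta)|^2\le N^{6g}\operatorname{rad}(\varphi|\operatorname{End}\mathcal H).\tag{6.3}$$

*Comparison with $\mathcal M_x$.* Glue a polygon $P$ to the boundary arc of $\Sigma$, so that the resulting surface has as many boundary arcs as Lemma 6.1 requires marked points. Give all endpoints the state $+$ and apply Lê's splitting homomorphism [Lê]. This gives a $\varphi$-equivariant algebra map
$$\mathrm{Sk}\to\mathcal S(\Sigma)\otimes\mathcal S(P).$$
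The Frobenius map for stated skein algebras is injective, has central image and commutes with splitting, and these algebras are finite over its image [KQ]. Its character on $\mathcal H$ is the trivial representation [Ko].

Choose an irreducible $\mathcal S(P)$-module $\mathcal H'$ over a generic Frobenius character, independent of $N$. On $\mathcal H\otimes\mathcal H'$, the $N$-th power of an arc with distinct endpoints acts by a scalar $\pm\det(v_l,v_{l'})\ne0$. The resulting character $x$ is $\varphi$-invariant, because $\Lambda\otimes1$ implements $\varphi$. So the image $\mathcal M$ of $\mathrm{Sk}$ in $\operatorname{End}(\mathcal H\otimes\mathcal H')$ is an equivariant quotient of $\mathcal M_x$.

Let $w_{s,l}\in\operatorname{End}\mathcal H'$ be the arc in $P$ from the glued edge, with state $s=\pm$, to the $l$-th free edge, with state $+$, for $l=1,2$. The boundary skein relation gives a constant matrix $\mathsf C$ such that $\sum_{s,s'}w_{s,l}\mathsf C^{ss'}w_{s',l'}$ is a nonzero multiple of the $++$ arc from edge $l$ to edge $l'$. This arc is zero for $l=l'$ and invertible for $l\neq l'$. So the $2\times2$ matrix $w$ over $\operatorname{End}\mathcal H'$ has a left inverse, and is therefore invertible.

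Take a tangle $\mathsf T$ in $\Sigma$ with $k$ endpoints, ordered by height. Extend its $j$-th endpoint at constant height to the edge $l_j\in\{1,2\}$. Its image in $\mathcal M$ is
$$\sum_{s_1,\dots,s_k}\mathsf T_{s_1\dots s_k}\otimes w_{s_1,l_1}\cdots w_{s_k,l_k}.$$
Inverting $w$ one index at a time shows that each $\mathsf T_{s_1\dots s_k}\otimes1$ lies in the span of $\mathcal M\cdot(1\otimes\operatorname{End}\mathcal H')$. Stated tangles span $\operatorname{End}\mathcal H$. Hence the map
$$\mathcal M\otimes\operatorname{End}\mathcal H'\to\operatorname{End}\mathcal H,\qquad u\otimes u'\mapsto\operatorname{Tr}_{\mathcal H'}\big(u(1\otimes u')\big),$$
is onto. It is equivariant when $\varphi$ acts trivially on $\operatorname{End}\mathcal H'$. Thus
$$\operatorname{rad}(\varphi|\operatorname{End}\mathcal H)\le\operatorname{rad}(\varphi|\mathcal M_x).$$
Proposition 6.2 and (6.3) complete the proof. ∎
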